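\documentclass[11pt, reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath, amssymb, amsthm, enumitem, hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\upshape (\roman*)}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\Db}{\mathrm{D^b}}
\newcommand{\Ku}{\mathcal{K}u}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\ttau}{\tilde{\tau}}
\newcommand{\sQ}{\mathsf{Q}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}

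\title{Irrationality of quartic double fivefolds singular along a line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cheng, Perry, and Zhao resolved the Kuznetsov component of a quartic double fivefold singular along a line by a nontrivially twisted Calabi--Yau threefold, and left open whether the fivefold is rational. We prove that the very general such fivefold is irrational. More generally, a very general quadric surface bundle of split type over $\PP^3$ with discriminant of degree at least $8$ is rational only when it has a section. The obstruction is integral, and comes from the monodromy of the quantum connection on transcendental cohomology.
\end{abstract}
\maketitle

\section{Introduction}

The ground field is $\bC$. A quartic double fivefold is a double cover $X \to \PP^5$ with quartic branch divisor. Its derived category decomposes as
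\[
\Db(X) = \langle \Ku(X), \sO_X, \sO_X(1), \sO_X(2), \sO_X(3) \rangle ,
\]
and for smooth $X$ the component $\Ku(X)$ is Calabi--Yau of dimension $3$. Kuznetsov's heuristics predict that $X$ can be rational only if $\Ku(X)$, or a crepant resolution of it when $X$ is singular, comes from a projective Calabi--Yau threefold. Cheng, Perry, and Zhao tested this prediction on quartics singular along a line.

\begin{thm}[{\cite[Theorem 1.3]{CPZ}}]\label{thm-CPZ}
If $X$ is branched along a general quartic singular along a line, then $\Ku(X)$ has a crepant categorical resolution $\Db(W^+, \mathcal{A}^+)$. Here $W^+$ is a non-projective Calabi--Yau threefold and $\mathcal{A}^+$ is an Azumaya algebra with nonzero Brauer class.
\end{thm}

Projection from the line makes $X$ birational to a quadric surface bundle over $\PP^3$. The Brauer class is nonzero exactly when this bundle has no rational section \cite[Lemma 3.6]{CPZ}. On a subfamily where a section exists, $X$ is rational and the twist disappears \cite[Theorem 1.5]{CPZ}. Whether the fivefolds of Theorem~\ref{thm-CPZ} are rational is left open there. Our first result strengthens the absence of a section to irrationality.

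\begin{thm}\label{main}
Let $X \to \PP^5$ be the double cover branched along a very general quartic singular along a line. Then $X$ is irrational.
\end{thm}

\begin{remark}
The line cannot be replaced by a plane: $X$ is then birational to a quadric threefold over $\bC(\PP^2)$, and is rational by Lang's theorem. On the other hand, we do not know how to replace ``very general'' by ``general'', and we prove nothing about stable rationality.
\end{remark}

Theorem~\ref{main} is one case of a classification. Let $d = (d_0, \dots, d_r)$ be nonnegative integers of the same parity. A \emph{quadric bundle of type $d$} over $\PP^n$ is a hypersurface
\[
\sum\nolimits_{i \leq j} a_{ij}(x)\, y_i y_j = 0, \qquad \deg a_{ij} = (d_i + d_j)/2,
\]
in the bundle of lines in $\bigoplus \sO_{\PP^n}(-\lfloor d_i/2 \rfloor)$. Its discriminant has degree $\sum d_i$.

\begin{thm}\label{main-types}
Let $Q \to \PP^3$ be a very general quadric surface bundle of type $d$, where $d_0 \leq d_1 \leq d_2 \leq d_3$ and $\sum d_i \geq 8$.
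\begin{enumerate}
\item If $d_1 = 0$, then $Q \to \PP^3$ has a section and $Q$ is rational.
\item If $d_1 > 0$, then $Q$ is irrational.
\end{enumerate}
\end{thm}

The essential case is that of octic discriminant, where the even Clifford algebra defines a Calabi--Yau category. The irrational types are then $(0,2,2,4)$, which gives Theorem~\ref{main}, together with $(1,1,1,5)$, $(1,1,3,3)$, and $(2,2,2,2)$. The last consists of the divisors of bidegree $(2,2)$ in $\PP^3 \times \PP^3$. One dimension lower, Hassett, Pirutka, and Tschinkel \cite{HPT} treated quartic double fourfolds singular along a line, and Schreieder \cite{Sch} treated quadric surface bundles over $\PP^2$. Both use unramified cohomology.

We use quantum cohomology, following the theory of atoms of Katzarkov, Kontsevich, Pantev, and Yu \cite{KKPY}, which rests on Iritani's blowup formula \cite{Iri}. By \cite[Theorem 5.8]{CKK}, a fivefold is irrational if one of its atoms contains a class with $p - q = 3$ and at most three independent Hodge classes; see also \cite{BGKM}. That criterion is suited to smooth quartic double fivefolds, where $\Ku(X)$ carries two Hodge classes. But $\Db(W^+, \mathcal{A}^+)$ has the rational cohomology of a Calabi--Yau threefold, with four Hodge classes, so we look for an obstruction that detects the twist.

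To find it, we degenerate $X$, in the manner of Nicaise and Ottem \cite{NO}, to two rational fivefolds meeting along a Verra fourfold $F$. If $X$ were rational, then so would be $F \times \PP^1$. Gu\'er\'e \cite{Gue}, building on \cite{OAI}, proved that $F$ itself is irrational. His argument uses that, in dimension four, Iritani's decomposition respects the classical decomposition of the transcendental lattice. The transcendental even cohomology of a fivefold occupies two degrees, and the eigenspaces of quantum multiplication vary with the parameters. We replace them by the vanishing lattices of a Fuchsian system, and follow these through a weak factorization. Vanishing vectors of such systems were studied for blowups of points by Milanov and Xia \cite{MX}.

\medskip
\noindent\textbf{Outline.}
In \S\ref{S:bundles} we reduce both theorems to Proposition~\ref{obstruction}. Since we do not assume that quantum cohomology converges, \S\ref{S:monodromy} sets up monodromy over a formal base. In \S\ref{S:quantum} we define a property of rationally connected fivefolds. In \S\ref{S:blowup} we prove that it is birationally invariant and deduce Proposition~\ref{obstruction}.

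\medskip
\noindent\textbf{Conventions.}
For $V$ smooth and projective, $(a,a') = \int_V aa'$. We write $T^{2k}(V)_\bQ$ for the unique sub-Hodge structure of $\rH^{2k}(V,\bQ)$ complementary to the Hodge classes, and $T^{2k}(V)$ for its intersection with $\rH^{2k}(V,\bZ)/\mathrm{torsion}$. In the middle degree this is the transcendental lattice $T(V)$. The lattice $T(n)$ is $T$ with its form multiplied by $n$. Hodge isometries are understood up to Tate twist.

\section{Quadric surface bundles over $\PP^3$}\label{S:bundles}

The quadric bundles of a given type form a base point free linear system. The general ones considered below are therefore smooth, and they are rationally connected. If $Q$ is a bundle over $\PP^3$ and $P \subset \PP^3$ is a plane, $Q_P$ denotes the restriction to $P$.

A quartic double fivefold singular along the line $x_0 = \dots = x_3 = 0$ has equation
\[
y_0^2 = \beta_{11} y_1^2 + \beta_{12} y_1 y_2 + \beta_{22} y_2^2 + \alpha_1 y_1 + \alpha_2 y_2 + \gamma,
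\]
where $\beta_{ij}$, $\alpha_i$, $\gamma$ are forms in $x$ of degrees $2$, $3$, $4$. This is the locus $y_3 = 1$ in a bundle of type $(0,2,2,4)$, and completing the square puts a general bundle of that type in this form. Hence Theorem~\ref{main} follows from Theorem~\ref{main-types}.

\subsection{Sextic discriminant}

\begin{lemma}\label{sextic}
Let $Q \to \PP^3$ be very general of type $(0,2,2,2)$ or $(1,1,1,3)$, and let $F = Q_P$ for a very general plane $P$. Then
\begin{enumerate}
\item $Q$ is birational to a smooth projective rationally connected fivefold with $h^{3,1} = 0$; and
\item $h^{3,1}(F) = 1$, and $T(F)(-1)$ is not Hodge isometric to the transcendental lattice of any smooth projective surface.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first type, $Q$ is a double cover of $\PP^3 \times \PP^2$ branched in bidegree $(2,2)$. It is thus a quadric threefold bundle over $\PP^2$, and is rational. In the second type, $Q$ is birational to a general cubic fivefold containing a plane, which is smooth. This proves (i).

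In the first type, $F$ is a very general Verra fourfold, that is, a double cover of $\PP^2 \times \PP^2$ branched in bidegree $(2,2)$. In the second, it is the blowup of a very general cubic fourfold containing a plane along that plane. In both cases $h^{3,1}(F) = 1$ and $T(F)$ has rank $21$ \cite{CKKM, Has}.

Suppose $T(F)(-1) \cong T(\Sigma)$, with $\Sigma$ minimal. Then $p_g(\Sigma) = 1$, so $K_\Sigma$ is nef, and Noether's formula gives
\[
21 + \rho(\Sigma) = b_2(\Sigma) = 22 - 8q(\Sigma) - K_\Sigma^2 .
\]
Thus $\rho = 1$ and $q = K_\Sigma^2 = 0$. It follows that $K_\Sigma$ is numerically trivial, so $\Sigma$ is a K3 surface of Picard rank $1$. For a cubic of discriminant $8$ this is excluded by \cite[Theorem 5.1.3]{Has}.

In the Verra case we compare discriminant groups; that of $T(\Sigma)$ is cyclic. Here $b_4(F) = 24$, so the Hodge classes have rank $3$. The fourfold $F$ is a general quadric section of the cone over $\PP^2 \times \PP^2$ with its vertex removed. By the Lefschetz theorem for smooth quasi-projective varieties \cite[Part II, \S1.2]{GM}, the map $\rH_4(F,\bZ) \to \rH_4(\PP^2 \times \PP^2, \bZ)$ is surjective. So the pullback of $\rH^4(\PP^2 \times \PP^2,\bZ)$ is saturated, and is the lattice of Hodge classes. Its form is twice a unimodular form. Hence $T(F)$ has discriminant group $(\bZ/2)^3$, which is not cyclic.
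\end{proof}

\subsection{Lowering the degree}
Let $\mathbf{K}$ be the field of Puiseux series in $t$. Write $\bZ[\Bir_k]$ for the free abelian group on birational classes of $k$-varieties. By \cite{KT, NO} there is a ring homomorphism $\Vol \colon \bZ[\Bir_{\mathbf{K}}] \to \bZ[\Bir_\bC]$ with the following property. If a proper strictly semistable scheme over $\bC[[t]]$ has closed fiber $D_1 \cup D_2$, then its geometric generic fiber has volume
\[
[D_1] + [D_2] - [(D_1 \cap D_2) \times \PP^1].
\]

Let $d = (d_0,d_1,d_2,d_3)$ be a type, in any order, with $d_3 \geq 2$, and put $d' = (d_0,d_1,d_2,d_3-2)$. Let $G(y_0,\dots,y_3,s)$ be a general form of type $(d_0,\dots,d_3,d_3-2)$ over $\PP^3$. Substituting $s = x_0y_3/t$ gives a bundle $Q$ of type $d$ over $\mathbf{K}$. Substituting $y_3 = 0$ gives a bundle $Q'$ of type $d'$ over $\bC$.

\begin{lemma}\label{degeneration}
Let $P_0 = \{x_0 = 0\}$ and let $P$ be a general complex plane. Then
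\[
\Vol [Q] = [Q'] + [\PP^5] - [Q'_{P_0} \times \PP^1]
\qquad\text{and}\qquad
\Vol [Q_P] = [Q'_P].
\]
\end{lemma}

\begin{proof}
By Bertini's theorem, $\{G = 0\}$ is a smooth sixfold on which $x_0y_3s = 0$ is a simple normal crossings divisor. The equations $G = x_0y_3 - ts = 0$ define a model of $Q$ over $\bC[[t]]$. Its closed fiber is the union of $Q'$ and a quadric threefold bundle over $P_0$, which is rational. They meet along $Q'_{P_0}$. The model is strictly semistable away from $x_0 = y_3 = s = t = 0$, where it has transversal threefold nodes. Blowing up one component gives a strictly semistable small resolution, whose strata are birational to the original ones. This gives the first formula.

Over $P$, the second component and the double locus become quadric bundles over the line $P \cap P_0$. Both are rational, so their contributions cancel.
\end{proof}

\subsection{Reduction to the double locus}
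We will prove the following in \S\ref{S:blowup}.

\begin{prop}\label{obstruction}
Let $F$ be a smooth projective fourfold with $h^{3,1}(F) = 1$. Suppose $F \times \PP^1$ is birational to a smooth projective rationally connected fivefold with $h^{3,1} = 0$. Then $T(F)(-1)$ is Hodge isometric to the transcendental lattice of a smooth projective surface.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main-types}]
If $d_1 = 0$, the equation restricts on $y_2 = y_3 = 0$ to a binary form with constant coefficients. A root of this form is a section, and (i) follows.

For (ii), take ``very general'' to mean that all coefficients are algebraically independent over $\bQ$. Consider the relation
\begin{equation}\label{relation}
[Q] + (k-1)[\PP^5] = \sum\nolimits_{i=1}^k [Q_{P_i} \times \PP^1]
\end{equation}
for a very general tuple $(Q, P_1, \dots, P_k)$ of type $d$ over an algebraically closed field of characteristic $0$. All such tuples are base changes of a single one, so the validity of \eqref{relation} depends only on $(d,k)$. For $k = 0$ it says that $Q$ is rational.

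If $G$ and the $P_i$ are very general, then so are the tuple $(Q, P_1, \dots, P_k)$ over $\mathbf{K}$ and, after a change of coordinates, the tuple $(Q', P_0, \dots, P_k)$. By Lemma~\ref{degeneration}, applying $\Vol$ to \eqref{relation} for $(d,k)$ gives \eqref{relation} for $(d',k+1)$.

Any type with $d_1 > 0$ and $\sum d_i \geq 8$ can be lowered to $(0,2,2,2)$ or $(1,1,1,3)$ in $k \geq 1$ such steps. So if its very general member is rational, then \eqref{relation} holds for one of these two types and some $k \geq 1$. Then $Q_{P_1} \times \PP^1$ is birational to $Q$ or to $\PP^5$. This contradicts Lemma~\ref{sextic} and Proposition~\ref{obstruction}.
\end{proof}

\section{Monodromy over a formal base}\label{S:monodromy}

\subsection{Fuchsian families}
A \emph{base} is a ring $R = \bC[y_1,\dots,y_a][[x_1,\dots,x_b]]$ with $b \geq 1$, carrying the $(x)$-adic topology. Let $N$ be a finite-dimensional complex vector space, and let $f \in R[\lambda]$ be monic with nonzero discriminant $\delta$. A \emph{Fuchsian family} on $N$ is an integrable system
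\[
dY = \Big(\Omega_\lambda\, d\lambda + \sum\nolimits_v \Omega_v\, dv\Big) Y,
\qquad \Omega_\lambda, \Omega_v \in \End(N) \otimes R[\lambda, f^{-1}],
\]
where $v$ runs over the variables of $R$, such that $\Omega_\lambda$ has at most simple poles at the roots of $f$, and
\[
\Omega_\lambda = \lambda^{-1} + O(\lambda^{-2}), \qquad \Omega_v = O(\lambda^{-1}) \qquad \text{as } \lambda \to \infty.
\]
For each $y \in N$, the equation in $\lambda$ has a unique solution $Y = \lambda y + O(1)$ at infinity. It solves the whole system, because $(\partial_v - \Omega_v)Y$ solves the equation in $\lambda$ and is $O(1)$. In this way we identify the solutions at infinity with $N$.

Let $\cC$ be a regular integral scheme with a projective, dominant, generically finite morphism to $\PP^1_R$. Let $D \subset \cC$ be a simple normal crossings divisor containing the preimages of $f = 0$ and $\lambda = \infty$, such that the closed fiber $\{x = 0\}$ is a union of components of $D$. Write $\cC^{\log}$ for the Kato--Nakayama space \cite{KN} of the closed fiber. It is obtained by passing to polar coordinates in local equations $z_1, \dots, z_s$ of the components of $D$. At a point of $\cC^{\log}$ over $p \in \cC$, we consider solutions with values in
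\[
N \otimes \widehat{\sO}_{\cC,p}[z_i^\alpha, \log z_i : 1 \leq i \leq s,\ \alpha \in \bC].
\]

\begin{lemma}\label{local-system}
These solutions form a local system of rank $\dim N$ on $\cC^{\log}$. It is compatible with pullback along morphisms of such pairs $(\cC,D)$.
\end{lemma}

\begin{proof}
The connection is regular along every prime divisor of $\PP^1_R$, since $\lambda$ gives a transversal direction at the generic point of each polar component. By Kedlaya \cite[\S\S0.3 and 1.4]{Ked3}, the irregularity of an integrable connection on such a scheme is a nef Cartier b-divisor, and is therefore bounded above by the pullback of its trace. The trace on $\PP^1_R$ is zero. So the connection is regular along every divisor over $\PP^1_R$, and hence along $D$.

It thus has a locally free logarithmic extension with exponents in a fixed set of representatives of $\bC/\bZ$ \cite[\S5.3]{Ked2}. In a suitable formal frame at $p$, the connection is $d - \sum B_i\, dz_i/z_i$ with constant commuting $B_i$. Expand this frame along a component of the closed fiber. The coefficients solve linear equations with regular singularities on that component, so they converge on a common neighborhood of $p$. The columns of $\prod z_i^{B_i}$ therefore give a basis of solutions at all nearby points.

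Under a morphism of pairs, each $z_i$ pulls back to a monomial times a unit. So a basis of solutions pulls back to a basis of solutions.
\end{proof}

\subsection{Monodromy along an arc}
An \emph{arc} is a continuous $\bC$-algebra map $R \to \bC[[t]]$ that kills neither $\delta$ nor the ideal $(x)$. Arcs exist: take general constants for the $y_i$ and general multiples of $t$ for the $x_i$. Pull the family back along an arc. After extracting a root of $t$, the roots $u$ of $f$ lie in $\bC[[t]]$. Construct $\cC$ from $\PP^1_{\bC[[t]]}$ by blowing up points until the sections $\lambda = u$ are disjoint.

Let $S$ be the fiber of $\cC^{\log}$ over $\arg t = 0$. It is a sphere with one hole for each root $u$ and one for $\infty$. The local system is trivialized by $N$ along the hole at $\infty$, so we obtain a representation of $\pi_1(S)$ on $N$. We call it the \emph{monodromy}. The surface $S$ is the union of an \emph{outer part}, coming from the original component $\PP^1_\bC$, and one piece $S_c$ for each root $c$ of $f|_{t=0}$. The piece $S_c$ contains the holes with $u(0) = c$. Adding roots to $f$ at which the system has no pole only adds holes with trivial monodromy.

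\begin{prop}\label{monodromy}
The monodromy has the following properties.
\begin{enumerate}
\item\label{monodromy.arc} It is independent of the arc, up to a homeomorphism of $S$ that matches the holes according to the roots of $f$ over $R$.
\item\label{monodromy.local} Around the hole $u$ it is given by the monodromy of the formal solutions in $\lambda - u$ over $\bC((t))$. It preserves every horizontal bilinear form with poles along $f$.
\item\label{monodromy.outer} On the outer part, the local system consists of the solutions of the system at $t = 0$.
\item\label{monodromy.map} Given families on $N'$ and $N$, a horizontal element $\Phi \in \Hom(N',N) \otimes \bC[[t,\lambda - c]]$ induces a map of local systems on $S_c$. Along the boundary with the outer part, this map is given by $\Phi|_{t=0}$.
\end{enumerate}
\end{prop}

\begin{proof}
Items \ref{monodromy.local} and \ref{monodromy.outer} follow from the description of the stalks. For \ref{monodromy.map}, note that the completed local rings of $\cC$ over $\lambda = c$ contain $\bC[[t,\lambda-c]]$, so $\Phi$ acts on solutions. The connection has no pole along the original component. Solutions at its point $\lambda = c$ can therefore be restricted to that component, and restriction commutes with multiplication by $\Phi$.

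For \ref{monodromy.arc}, let $R'$ be the normalization of $R$ in the splitting field of $f$. Away from $\{\delta = 0\}$, the roots and $\infty$ define a map from $\Spec R'$ to the space of stable maps $\overline{M}_{0,n+1}(\PP^1,1)$, where $n = \deg f$. Resolve this map by a projective modification $B \to \Spec R'$ centered over $\{\delta = 0\} \cup \{x = 0\}$. We may take $B$ regular, with the preimages of these two loci being divisors whose union has simple normal crossings. Pull back the universal curve to $B$. By \cite[Proposition 3.6]{dJ}, a modification centered in its singular locus gives a semistable curve $\cC \to B$ with regular total space.

Lemma~\ref{local-system} applies to $\cC$, and $\cC^{\log} \to B^{\log}$ is a fiber bundle by \cite[Theorem 5.1]{NaO}. The closed fiber of $B$ is connected, since $B$ is integral and proper over the complete ring $R$. Hence $B^{\log}$ is connected. The local system is trivialized by $N$ along the entire section at infinity, so all fibers have the same monodromy up to homeomorphism.

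Finally, every arc lifts to $B$ after extracting a root of $t$. The minimal resolution of the pullback of $\cC$ differs from the model defining $S$ by blowups of smooth points of the closed fiber. These only insert cylinders and discs into $S$. So the monodromy along the arc is that of a fiber of $\cC^{\log} \to B^{\log}$.
\end{proof}

\section{Quantum cohomology: the transcendental part}\label{S:quantum}

\subsection{The Fuchsian system}
Let $V$ be a smooth projective variety, and put $M = M_V = \bigoplus_k T^{2k}(V)_\bC$. Consider the big quantum product $\star$ at a parameter $\tau$ ranging over the complex span of the Hodge classes. Write $\tau_k$ for its component of degree $k$. The Novikov variables $\sQ^\beta$ are indexed by numerical curve classes.

Choose nef divisors $H_i$ that span the rational N\'eron--Severi group and have ample sum. Setting $\sQ^\beta = \prod x_i^{H_i \cdot \beta}$ defines the product over the \emph{standard base}
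\[
R = \bC[\tau_k : k \neq 2][[x, \tau_2]].
\]
Virtual classes are algebraic, so quantum multiplication by a Hodge class preserves $M$. On $M$ we thus have the operators
\[
E = \Big(c_1(V) + \sum (1 - \tfrac{k}{2})\tau_k\Big) \star, \qquad
A = \Big(d\tau + \sum H_i \frac{dx_i}{x_i}\Big) \star, \qquad
\mu = \frac{\deg - \dim V}{2}.
\]
The operator $E$ is self-adjoint and $\mu$ is skew. The quantum connection has components $d + A/z$ and $z\partial_z - E/z + \mu$. Its flatness gives $[A,E] = 0$ and $dE = A + [A,\mu]$. Put $\theta = \frac12 - \mu$. For each $k$, the Laplace transform is the integrable system
\begin{equation}\label{second}
(\lambda - E)\, \partial_\lambda I = (\theta + k) I, \qquad d_R I = -A\, \partial_\lambda I,
\end{equation}
known as the second structure connection \cite[Chapter II]{Man}.

Suppose now that $V$ is a threefold or a rationally connected fivefold. Then $M = M^- \oplus M^+$, where $\mu = \pm\frac12$ on $M^\pm$. The summands are $T^2_\bC$ and $T^4_\bC$ for a threefold, and $T^4_\bC$ and $T^6_\bC$ for a fivefold. Both are isotropic, and $\theta$ is the projection onto $M^-$. For $k = 0$, the constant vectors in $M^+$ solve \eqref{second}, and $Y = \theta I$ satisfies
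\begin{equation}\label{system}
dY = \theta\, (d\lambda - A)(\lambda - E)^{-1}\, Y .
\end{equation}
This system on $M^-$ has no pole along $x_i = 0$, because the residue of $A$ there is cup product with $H_i$, which $\theta$ kills. Define
\[
b(y,y') = \int_V c_1(V)\, y y' \qquad \text{for } y, y' \in M^-.
\]
By the dimension and divisor axioms, all quantum corrections to $(Ey,y')$ vanish. Thus $(Ey,y') = b(y,y')$.

Let $u$ be an eigenvalue of $E$ over the algebraic closure of the fraction field of $R$. Write $M_u$ for its generalized eigenspace and $e_u$ for the projector onto it. The pairing is nondegenerate on $M_u$. We call $u$
\begin{itemize}
\item \emph{reflective} if $E = u$ on $M_u$ and $e_u \mu e_u = 0$;
\item \emph{apparent} if $\ker(E - u) \cap M^+$ has dimension $\frac12 \dim M_u$.
\end{itemize}
We call $V$ \emph{tame} if every eigenvalue is reflective or apparent. Let $f$ be the product of the distinct factors $\lambda - u$.

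\begin{lemma}\label{reflections}
If $V$ is tame, then \eqref{system} is a Fuchsian family whose monodromy preserves $b$. Moreover,
\begin{enumerate}
\item the monodromy around an apparent eigenvalue is trivial; and
\item the monodromy around a reflective eigenvalue $u$ is the reflection $s_L$, equal to $-1$ on $L$ and to $1$ on $L^\perp$, for a $b$-nondegenerate subspace $L \subset M^-$ of dimension $\dim M_u$.
\end{enumerate}
\end{lemma}

\begin{proof}
The adjoint of $\theta$ is $1 - \theta$. Differentiating shows that $(Y, (\lambda - E)^{-1}Y')$ is independent of $\lambda$ for solutions $Y, Y'$. On the solutions $\lambda y + O(1)$ and $\lambda y' + O(1)$, its value is $(y,Ey') = b(y,y')$. So this form is horizontal and equals $b$ at infinity.

It remains to analyze each pole and apply Proposition~\ref{monodromy}\ref{monodromy.local}. The following computations also hold after pullback to an arc.

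Let $u$ be apparent, and put $W = \ker(E-u) \cap M^+$. Then $W$ is Lagrangian in $M_u$, so self-adjointness gives $(E - u)M_u \subset W$. Hence $\Omega_\lambda = \theta(\lambda - E)^{-1}$ has a simple pole at $u$, with residue $\theta e_u$. For $w \in W$ we have
\[
(\Omega_\lambda y, w) = (y,w)/(\lambda - u).
\]
Thus $\Omega_\lambda$ preserves $N_0 = M^- \cap W^\perp$ and acts on $M^-/N_0$ by $(\lambda - u)^{-1}$. On $N_0$ it has no pole, since $e_u N_0 \subset W$. Rescaling a complement of $N_0$ by $\lambda - u$ removes the singularity, which proves (i).

Let $u$ be reflective. The pole is again simple with residue $\theta e_u$. Since $e_u \theta e_u = \frac12 e_u$, the map $\theta$ is injective on $M_u$, and the residue is half of a projector onto $\theta M_u$. So the monodromy is an involution. Its $(-1)$-eigenspace consists of the solutions $(\lambda - u)^{1/2}(\theta v + \cdots)$ with $v \in M_u$. The horizontal form on these is $(\theta v, e_u \theta v') = \frac14 (v,v')$, which is nondegenerate. This proves (ii).
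\end{proof}

The subspaces $L$ arising from all simple loops around reflective eigenvalues are the \emph{vanishing spaces} of $V$. By Proposition~\ref{monodromy}\ref{monodromy.arc}, they do not depend on the arc.

They do not depend on the $H_i$ either. Given a second collection $H_j'$, adjoin polynomial variables $x_j'$ and multiply $\sQ^\beta$ by $\prod (x_j')^{H_j' \cdot \beta}$. The resulting base maps to the standard base for $H$ by $x' = 1$, and it also maps to the standard base for $H \cup H'$. Arcs of either are arcs of this base, so Proposition~\ref{monodromy}\ref{monodromy.arc} applies again.

\subsection{Surfaces and threefolds}
Let $Z$ be a uniruled threefold with $M_Z \neq 0$. Since $h^{2,0}(Z) \neq 0$, its maximal rationally connected quotient is a surface. The general fiber is a $\PP^1$ of class $\beta_0$ with $c_1(Z) \cdot \beta_0 = 2$. By \cite{Sar}, $Z$ is birational to a standard conic bundle $\varphi$ over a smooth projective surface $\Sigma$. The groups $T^2$ and $T^4$ are birational invariants of threefolds, so we have integral maps
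\[
\varphi^* \colon T(\Sigma) \to T^2(Z) \qquad\text{and}\qquad \varphi_* \colon T^4(Z) \to T(\Sigma).
\]
The first is an isomorphism. Indeed, it is one over $\bQ$ because all $2$-forms come from $\Sigma$. Its image is saturated by the Leray spectral sequence, since conics are simply connected and have torsion free $\rH^2$. We also have
\begin{equation}\label{conic-form}
\int_Z c_1(Z)\, \varphi^*\gamma\, \varphi^*\gamma' = 2(\gamma,\gamma').
\end{equation}

\begin{lemma}\label{centers}
Let $Z$ be smooth and projective with $M_Z \neq 0$.
\begin{enumerate}
\item If $Z$ is a surface, then $E = \tau_0$ and $\mu = 0$ on $M_Z$.
\item If $Z$ is a non-uniruled threefold, then $\tau_0$ is the only eigenvalue, and it is apparent.
\item If $Z$ is a uniruled threefold, the eigenvalues are $\tau_0 \pm \sqrt{\kappa}$, where $\kappa$ is $\sQ^{\beta_0}$ times a unit. Both are reflective, and the solutions of \eqref{system} are $\sqrt{(\lambda - \tau_0)^2 - \kappa}\; y$ for $y \in M_Z^-$.
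\end{enumerate}
\end{lemma}

\begin{proof}
A class in $T^2(Z)$ has degree zero on every curve. By the divisor axiom, its quantum products are cup products. This gives (i). For a threefold it shows, with self-adjointness, that $E - \tau_0$ exchanges $M^-$ and $M^+$. It acts by $c_1(Z)$ on $M^-$, and by some map $C \colon M^+ \to M^-$.

The entries $(Cw,w')$ are sums of invariants $\langle w,w',\tau,\dots,\tau \rangle_\beta$. Write each virtual class as a combination of images of smooth projective varieties $\mathcal{M}$. If $\mathrm{ev}_1 \colon \mathcal{M} \to Z$ is not dominant, then $\mathrm{ev}_1^*$ kills $\rH^{3,1}(Z)$, and hence all of $T^4(Z)_\bQ$. In case (ii) this gives $C = 0$, as required.

In case (iii), suppose $\mathrm{ev}_1$ is dominant. Then the general curve covers a fiber of $\varphi$. So $\beta$ is a multiple of $\beta_0$, and $\varphi\circ \mathrm{ev}_1 = \varphi\circ \mathrm{ev}_2$ as rational maps. By hard Lefschetz, write $w = h\,\varphi^*\gamma$ and $w' = h\,\varphi^*\gamma'$ with $h$ ample. The integrand on $\mathcal{M}$ depends on $\gamma$ and $\gamma'$ only through $\gamma\gamma' \in \rH^4(\Sigma)$. Hence $C = \frac12 \kappa\, \varphi^*\varphi_*$ for a series $\kappa$ in $\sQ^{\beta_0}$. The general fiber is unobstructed, so the first term of $\kappa$ is $4\sQ^{\beta_0}e^{\tau_2 \cdot \beta_0}$.

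By \eqref{conic-form}, $(E - \tau_0)^2 = \kappa$. Since $\mu$ anticommutes with $E - \tau_0$, it exchanges the two eigenspaces, so both eigenvalues are reflective. Finally, $\Omega_\lambda = (\lambda - \tau_0)/((\lambda - \tau_0)^2 - \kappa)$.
\end{proof}

\subsection{Admissible fivefolds}
Let $V$ be a smooth projective rationally connected fivefold, and let $L \subset M^-$ be $b$-nondegenerate. Define $P_L \colon M^+ \to L$ by
\[
b(P_L w, y) = 2(w,y) \qquad \text{for all } y \in L.
\]
We say that $L$ is \emph{of surface type} if
\begin{itemize}
\item $L \cap T^4(V)$ is a sub-Hodge structure spanning $L$ which, with the form $b$, is Hodge isometric to $T(\Sigma)(-2)$ for a smooth projective surface $\Sigma$; and
\item $P_L$ maps $T^6(V)$ into $T^4(V)$.
\end{itemize}
We call $V$ \emph{admissible} if it is tame and all its vanishing spaces are of surface type.

\begin{lemma}\label{generators}
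Let $V$ be tame. Choose simple loops, one around each eigenvalue, that generate $\pi_1(S)$. If their vanishing spaces are of surface type, then $V$ is admissible.
\end{lemma}

\begin{proof}
The reflection $s_L$ and its transpose are
\[
y \mapsto y - P_L(c_1(V)\, y) \qquad\text{and}\qquad w \mapsto w - c_1(V)\, P_L w .
\]
If $L$ is of surface type, these are Hodge automorphisms of $T^4(V)$ and $T^6(V)$. The same is then true of every monodromy operator $g$ and its transpose $g^t$. Every vanishing space has the form $gL$, with $L$ one of the chosen spaces. Since $g$ preserves $b$, we have $P_{gL} = g P_L g^t$. Hence $gL$ is of surface type.
\end{proof}

\section{Birational invariance}\label{S:blowup}

Let $V$ be a smooth projective rationally connected fivefold. Let $\pi \colon \tV \to V$ be the blowup along a smooth connected center $Z$ of codimension $r \geq 2$. Write $j \colon \Lambda \hookrightarrow \tV$ for the exceptional divisor and $p \colon \Lambda \to Z$ for its projection. Put $\bar\gamma = j_*p^*\gamma$, and let $\overline{M}$ be the image of $T^2(Z)_\bC$ under this map. Then
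\[
M_{\tV}^- = \pi^*M_V^- \oplus \overline{M},
\]
and $\overline{M} = 0$ for $r \geq 4$.

\begin{prop}\label{invariance}
The fivefold $\tV$ is admissible if and only if $V$ is admissible.
\end{prop}

\subsection{Iritani's decomposition}
Choose ample divisors $H_i$ spanning the rational N\'eron--Severi group of $V$, such that $\pi^*\sum H_i - \Lambda$ is ample. On $\tV$ use this divisor, with variable $q$, and the $\pi^*H_i$, with variables $x_i$. Denote the parameter by $\ttau$.

Since $q$ has positive degree $r - 1$, the quantum product is defined over $\bC[q][[x,\ttau]]$. We may therefore set $q = 1$ and work over
\[
R_1 = \bC[[x,\ttau]].
\]
This changes neither the number of eigenvalues nor their kinds. Indeed, the substitution $a \mapsto s^{\deg a}\, a|_{q=1}$ on homogeneous series is injective, and it carries $E$ to $s^{1-\mu} E|_{q=1}\, s^{\mu}$. Both $\bC[q][[x,\ttau]]$ and the standard base embed in $\bC[[q,x,\ttau]]$. So if $\tV$ is tame, Proposition~\ref{monodromy}\ref{monodromy.arc} lets us compute its monodromy on an arc of $R_1$.

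Iritani \cite[Theorem 5.18]{Iri} constructs an invertible formal change of variables $\ttau \mapsto (\tau, \varsigma_0, \dots, \varsigma_{r-2})$ and a homogeneous isomorphism $\Psi$. The latter identifies the quantum connection of $\tV$ with the sum of that of $V$ at $\tau$ and those of $Z$ at the $\varsigma_l$. Both are equivariant for the Hodge group \cite[Proposition 8]{Iri2}, so they restrict to Hodge parameters and to transcendental parts. At $q = 1$ we obtain a horizontal isomorphism over $R_1[[z]]$
\[
U = \Psi^{-1} = \sum\nolimits_{k \geq 0} U_k z^k \colon M_V \oplus M_Z^{\oplus (r-1)} \to M_{\tV}.
\]
Here the Novikov variable of a curve class $\beta$ on $V$ or $Z$ becomes $\prod x_i^{H_i \cdot \beta}$. In particular, the standard base of $V$ injects into $R_1$, and the series $\kappa$ of Lemma~\ref{centers} remains nonzero.

We need the initial terms at $x = \ttau = 0$, which are listed in \cite[\S2, (b), (d), (e)]{Iri2}. First, at that point $E$ acts on $M_V$ by $c_1(V)$, and on the $l$-th copy of $M_Z$ by a constant plus $c_1(Z)$. These $r - 1$ constants are distinct and nonzero; for $r = 2$ the constant is $-1$. Second, inverting the leading terms of $\Psi$ gives, before setting $q = 1$,
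\[
U(a) = \pi^*a + O(q^{-1/(r-1)}) \ \text{ for } a \in M_V, \qquad
U(\gamma) = \varepsilon \bar\gamma + O(q^{-1}) \ \text{ for } \gamma \in M_Z \text{ if } r = 2,
\]
where $\varepsilon$ is a nonzero constant.

To treat these two cases together, let $V'$ denote either $V$ or, when $r = 2$, the threefold $Z$. Accordingly put $c = 0$ and $\iota = \pi^*$, or $c = -1$ and $\iota(\gamma) = \varepsilon\bar\gamma$. Operators on $M_{V'}$ carry a prime. By homogeneity, the blocks $\theta U_0|_{M_{V'}^-}$ and $\theta U_1|_{M_{V'}^+}$ have degree zero in $q$, and $\theta U_0|_{M_{V'}^+}$ has positive degree. Thus at the closed point of $\Spec R_1$,
\begin{equation}\label{initial}
\theta U_0 = \iota \ \text{ on } M_{V'}^-, \qquad \theta U_0 = \theta U_1 = 0 \ \text{ on } M_{V'}^+ .
\end{equation}

\subsection{Comparison of vanishing spaces}
We now prove Proposition~\ref{invariance}.

\smallskip
\noindent\textbf{Step 1.}
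At the closed point of $\Spec R_1$, the solutions of \eqref{system} for $\tV$ are
\begin{equation}\label{closed}
\lambda\, \pi^*y + g(\lambda)\, \bar\gamma, \qquad y \in M_V^-,\ \bar\gamma \in \overline{M},
\end{equation}
where $g = \lambda + 1$ if $r = 2$, and $g = \sqrt{\lambda^2 + 4}$ if $r = 3$.

Indeed, only multiples $k\ell$ of the class of a line in a fiber of $p$ contribute to $E$. Their two-point cycles have dimension $4 + k(r-1)$, and are supported on $\Lambda \times_Z \Lambda$, which has dimension $r + 3$. So only $k = 1$ contributes. The lines are unobstructed, whence
\[
E = c_1(\tV) + (r-1)\, j_*p^*p_*j^* .
\]
For $r = 2$, the second term preserves degrees, kills $\pi^*M_V$, and is $-1$ on $\overline{M}$. For $r = 3$ it lowers degrees, so $\Omega_\lambda = \lambda(\lambda^2 - E^2)^{-1}$. In this case $E^2 = 0$ on $\pi^*M_V^-$, because $M_V^-$ restricts to zero on $Z$. Also $E^2 = -4$ on $\overline{M}$, because $p_*j^*(c_1(\tV)\bar\gamma) = -2\gamma$. For $r \geq 4$ the second term vanishes on $M_{\tV}$. This proves \eqref{closed}.

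\smallskip
\noindent\textbf{Step 2.}
We turn $U$ into a map between the systems \eqref{second} with $k = 0$. Given a solution $I_0$ for $V'$, put
\[
I_{-1} = \partial_\lambda I_0, \qquad I_k = (\theta' + k)^{-1}(\lambda - E') I_{k-1} \quad \text{for } k \geq 1 .
\]
The flatness relations show inductively that $\partial_\lambda I_k = I_{k-1}$ and $d_R I_k = -A' I_{k-1}$. Define $\Phi$ by $\Phi I_0 = \sum_{k \geq 0} U_k I_k$. At the closed point $E' - c$ raises degrees, so this sum converges to an element
\[
\Phi \in \Hom(M_{V'}, M_{\tV}) \otimes R_1[[\lambda - c]].
\]
Horizontality of $U$ says that $EU_0 = U_0E'$, $AU_0 = U_0A'$, and
\begin{equation}\label{gauge}
EU_{k+1} - U_{k+1}E' = (k + \mu)U_k - U_k\mu', \qquad
dU_k = U_{k+1}A' - AU_{k+1}.
\end{equation}
Therefore
\begin{align*}
(\lambda - E)\,\partial_\lambda (\Phi I_0)
 &= \sum U_k(\theta' + k)I_k - \sum \big((k+\mu)U_k - U_k\mu'\big) I_k = \theta\, \Phi I_0, \\
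d_R(\Phi I_0) &= \sum (dU_k) I_k - \sum U_k A' I_{k-1} = -A\, \partial_\lambda (\Phi I_0).
\end{align*}
So $\Phi$ is horizontal.

\smallskip
\noindent\textbf{Step 3.}
The map $\Phi$ descends to the systems \eqref{system}. To see this, let $w \in M_{V'}^+$. Then $w$ is a solution of \eqref{second}, so $Y = \theta\Phi w$ solves \eqref{system} for $\tV$. At the closed point, its value and derivative at $\lambda = c$ are $\theta U_0 w$ and $\theta U_1 w$. These vanish by \eqref{initial}, so $Y$ vanishes at the closed point by \eqref{closed}. The system \eqref{system} has coefficients in $\bC((\lambda - c))[[x,\ttau]]$, with no poles in $x$ or $\ttau$. A solution is therefore determined by its restriction to the closed point, and $Y = 0$.

Hence $\theta\Phi = \overline\Phi\, \theta'$, where $\overline\Phi \in \Hom(M_{V'}^-, M_{\tV}^-) \otimes R_1[[\lambda - c]]$ is horizontal for \eqref{system}. At the closed point, $c - E'$ maps $M_{V'}^-$ into $M_{V'}^+$ and kills $M_{V'}^+$. So \eqref{initial} gives $\overline\Phi(c) = \iota$ there, and in particular $\overline\Phi$ is split injective. The solutions for $V'$ at the closed point are $(\lambda - c)y$. Comparing with \eqref{closed}, we find that at the closed point
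\begin{equation}\label{transport}
\overline\Phi\big((\lambda - c)\,y\big) = (\lambda - c)\,\iota(y).
\end{equation}

\smallskip
\noindent\textbf{Step 4.}
We show that $\tV$ is tame if and only if $V$ is. The isomorphism $U_0$ identifies the eigenvalues of $\tV$ with the disjoint union of those of $V$ and of the copies of $Z$. It preserves the two conditions for being reflective: multiply the first equation of \eqref{gauge}, with $k = 0$, by the projectors on both sides.

Let $u$ be an eigenvalue of $V'$. Then $u - c$ is topologically nilpotent in a finite extension of $R_1$, so we may evaluate $\Phi$ at $\lambda = u$. For $w \in \ker(E' - u)$ we have $\Phi(u)w = U_0w$, and thus
\[
\theta U_0 w = \overline\Phi(u)\, \theta' w .
\]
Since $\overline\Phi(u)$ is injective, $U_0 w$ lies in $M_{\tV}^+$ if and only if $w$ lies in $M_{V'}^+$. So being apparent is preserved as well. By Lemma~\ref{centers}, every eigenvalue coming from $Z$ is reflective or apparent. The claim follows.

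\smallskip
\noindent\textbf{Step 5.}
Assume that both fivefolds are tame, and choose an arc of $R_1$. Choose generating loops as in Lemma~\ref{generators} that run through the outer part to one of the pieces $S_c$, go around a hole within that piece, and return.

Apply Proposition~\ref{monodromy}\ref{monodromy.outer} and \ref{monodromy.map} together with \eqref{transport}. They show that $\iota$ intertwines the monodromies of $V'$ and $\tV$ along the loops in $S_c$. Corresponding vanishing spaces have equal dimension by Lemma~\ref{reflections}. So the vanishing spaces of the chosen loops on $\tV$ are as follows.
\begin{itemize}
\item The eigenvalues from $V$ give the spaces $\pi^*L$, where $L$ runs over the vanishing spaces of a generating system of loops for $V$.
\item If $r = 2$, then by Lemma~\ref{centers} the eigenvalues from $Z$ give $\overline{M}$ if $Z$ is uniruled, and nothing otherwise.
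\item If $r = 3$, each eigenvalue from $Z$ is alone in its piece. Its monodromy can thus be read from \eqref{closed}, and its vanishing space is $\overline{M}$.
\end{itemize}

\smallskip
\noindent\textbf{Step 6.}
It remains to compare lattices. The map $\pi^*$ preserves $b$, and embeds $T^4(V)$ and $T^6(V)$ as direct summands, with retraction $\pi_*$. Moreover $P_{\pi^*L} = \pi^* P_L \pi_*$. Hence $\pi^*L$ is of surface type if and only if $L$ is.

Suppose $\overline{M} \neq 0$ occurs as a vanishing space. For $r = 2$ let $\varphi$ and $\Sigma$ be as in \eqref{conic-form}, and for $r = 3$ put $\Sigma = Z$ and $\varphi = \mathrm{id}$. By the blowup formula for integral cohomology, $\overline{M} \cap T^4(\tV)$ is the image of $T^2(Z) = \varphi^*T(\Sigma)$. From $c_1(\tV) = \pi^*c_1(V) - (r-1)\Lambda$ we compute
\[
b(\bar\gamma, \bar\gamma') = -\int_Z c_1(Z)\,\gamma\gamma' \ \text{ if } r = 2, \qquad
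b(\bar\gamma, \bar\gamma') = -2\int_Z \gamma\gamma' \ \text{ if } r = 3 .
\]
In both cases the lattice is $T(\Sigma)(-2)$, using \eqref{conic-form} for $r = 2$. It follows that
\[
P_{\overline{M}}(w) = -\,j_*p^*\varphi^*\varphi_*p_*j^*w ,
\]
which is integral. So $\overline{M}$ is of surface type. Lemma~\ref{generators}, applied to $V$ and to $\tV$, now gives Proposition~\ref{invariance}. \qed

\subsection{The double locus}
We can now finish the proof of Theorems~\ref{main} and~\ref{main-types}.

\begin{proof}[Proof of Proposition~\ref{obstruction}]
A rationally connected fivefold with $h^{3,1} = 0$ has $M = 0$, so it is admissible. By weak factorization \cite{AKMW}, it is connected to $V = F \times \PP^1$ by blowups and blowdowns of smooth projective varieties along smooth centers. Proposition~\ref{invariance} shows that $V$ is admissible.

We have $(T^4(V), b) = T(F)(2)$, and $T^6(V)$ is $T(F)$ times the point class of $\PP^1$. Set $\tau = 0$ and retain only multiples of the class $\beta_0$ of a fiber of $V \to F$. The block $M^+ \to M^-$ of $E$ then becomes $2\sQ^{\beta_0}$ times the identity of $T(F)_\bC$. So this block is injective before specialization too, and no eigenvalue is apparent.

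Hence $V$ has a nonzero vanishing space $L$, which is of surface type. Since $h^{4,0}(F) = 0$ and $h^{3,1}(F) = 1$, the Hodge structure $T(F)_\bQ$ is simple. Thus $L = T(F)_\bC$, and $T(F)(2) \cong T(\Sigma)(-2)$ for some surface $\Sigma$.
\end{proof}

\end{document}
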